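\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\title{Multiplicative length functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{conj}[lem]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\theoremstyle{definition}
\newtheorem{exm}[lem]{Example}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Ob}{\operatorname{\mathsf{Ob}}}
\newcommand{\Spc}{\operatorname{\mathsf{Spc}}}
\newcommand{\per}{\operatorname{\mathsf{per}}}
\newcommand{\Hom}{\operatorname{\mathsf{Hom}}}
\newcommand{\End}{\operatorname{\mathsf{End}}}
\newcommand{\Ker}{\operatorname{\mathsf{Ker}}}
\newcommand{\Res}{\operatorname{\mathsf{Res}}}
\newcommand{\Inf}{\operatorname{\mathsf{Inf}}}
\newcommand{\length}{\operatorname{\mathsf{length}}}
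\newcommand{\SH}{\mathsf{SH}}
\newcommand{\one}{\mathbf 1}
\newcommand{\lto}{\longrightarrow}
\def\Si{\Sigma}
\def\Ga{\Gamma}
\def\C{{\mathsf C}}
\def\D{{\mathsf D}}
\def\E{{\mathsf E}}
\def\I{{\mathsf I}}
\def\M{{\mathsf M}}
\def\sP{{\mathsf P}}
\def\sQ{{\mathsf Q}}
\def\Sc{{\mathsf S}}
\def\frS{{\mathfrak S}}
\def\bbF{{\mathbb F}}
\def\bbQ{{\mathbb Q}}
\def\bbR{{\mathbb R}}
\def\bbZ{{\mathbb Z}}

\begin{document}

\begin{abstract}
  We attach to each point of the Balmer spectrum a function on objects
  which is additive, multiplicative, and subadditive on exact
  triangles. For finite spectra, finite equivariant spectra, and
  perfect complexes we show that there are no other real valued
  functions with these properties. This characterises the ranks of the
  Morava $K$-theories and leads to a quantitative thick subcategory
  theorem: a formula for the growth rate of the number of copies of
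  $Y^{\otimes n}$ needed to build $X^{\otimes n}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\C$ be a tensor triangulated category.\footnote{Throughout, this
  means the homotopy category of an essentially small, idempotent
  complete, stable symmetric monoidal $\infty$-category in which
  $\otimes$ is exact in each variable and each object $X$ has a dual
  $X^\vee$. Tensor functors are exact and symmetric monoidal.} A
homology theory $H_*$ on $\C$ with a K\"unneth formula and with values
in finite dimensional vector spaces over a graded field yields a
function
\[\rho\colon\Ob\C\lto\bbR_{\ge 0},\quad X\mapsto\dim H_*(X).\]
Its zeros form a prime thick tensor ideal, that is, a point of the
spectrum $\Spc\C$ of Balmer \cite{Ba2005}. This raises three
questions:
\begin{itemize}
\item[--] does every point come with a function of this kind,
\item[--] is the function determined by the point, and
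\item[--] what do its non-zero values say about $\C$?
\end{itemize}

The idea of using length functions as points of a triangulated
category goes back to Krause \cite{Kr2016}. His space of irreducible
cohomological functions on the perfect complexes over a commutative
ring contains the prime spectrum, but it is infinite already for the
dual numbers. We show that in the principal examples one further
axiom, multiplicativity, cuts out exactly the Balmer spectrum.

\begin{defn}\label{de:length}
  A \emph{length function} on a triangulated category is a function
  $\chi$ on the objects with values in $\bbR_{\ge 0}$ such that
  \begin{enumerate}
  \item $\chi(X\oplus Y)=\chi(X)+\chi(Y)$ and $\chi(\Si X)=\chi(X)$,
    and
  \item $\chi(Y)\le\chi(X)+\chi(Z)$ for each exact triangle
    $X\to Y\to Z\to$.
  \end{enumerate}
  A length function $\rho$ on $\C$ is \emph{multiplicative} if
  \begin{enumerate}
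  \item[(3)] $\rho(X\otimes Y)=\rho(X)\rho(Y)$ and $\rho(\one)=1$.
  \end{enumerate}
\end{defn}

Length functions are the rank functions of Chuang and Lazarev
\cite{CL2021}. A cohomological function in the sense of \cite{Kr2016}
gives one by summing over all shifts, provided that these sums are
finite. We do not assume that the values are integers, nor that they
come from a functor.

For a prime $\sP$ let $\C_\sP$ be the idempotent completion of
$\C/\sP$. Let $b_\sP(X)$ be the supremum of the numbers $N$ such that
$X$ is a direct sum of $N$ non-zero objects in $\C_\sP$, and set
\[\rho_\sP(X)=\lim_{n\to\infty}b_\sP(X^{\otimes n})^{1/n}
\in\{0\}\cup[1,\infty].\]

\begin{thm}\label{th:exist}
  Let $\sP$ be a prime of a tensor triangulated category $\C$.
  \begin{enumerate}
  \item The function $\rho_\sP$ satisfies the three conditions of
    Definition~\ref{de:length} (with $0\cdot\infty=0$) and vanishes
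    precisely on $\sP$.
  \item For a prime $\sQ$ we have $\sP\subseteq\sQ$ if and only if
    $\rho_\sP\ge\rho_\sQ$.
  \item If $F\colon\C\to\D$ is a tensor functor and $\sP=F^{-1}(\sQ)$
    for a prime $\sQ$ of $\D$, then $\rho_\sP=\rho_\sQ\circ F$.
  \end{enumerate}
\end{thm}

Call an object a \emph{generator} if the thick subcategory it
generates is the whole category. When $\one$ is a generator,
$\rho_\sP$ is finite by (1). Thus each prime of the category of
perfect modules over any $E_\infty$-ring is the kernel of a
multiplicative length function, whether or not a residue field is
available. Our main result is a converse.

\begin{thm}\label{th:main}
  Let $\C$ be one of the following categories:
  \begin{enumerate}
  \item the finite spectra, or the finite $p$-local spectra;
  \item the compact genuine $\Ga$-spectra for a finite group $\Ga$;
  \item the perfect complexes on a quasi-compact and quasi-separated
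    scheme;
  \item the perfect modules over a rational $E_\infty$-ring.
  \end{enumerate}
  Then $\sP\mapsto\rho_\sP$ is a bijection from $\Spc\C$ onto the set
  of multiplicative length functions on $\C$.
\end{thm}

The first case is the hardest. For a finite $p$-local spectrum $X$ and
$0\le h\le\infty$ write $k_h(X)=\dim_{K(h)_*}K(h)_*(X)$, where $K(h)$
is Morava $K$-theory, with $K(0)=H\bbQ$ and $K(\infty)=H\bbF_p$. In
this case the theorem takes the following form.

\begin{thm}\label{th:morava}
  The multiplicative length functions on finite $p$-local spectra are
  precisely $k_0,k_1,\ldots,k_\infty$.
\end{thm}

We turn to the third question. The thick subcategory theorems of
Hopkins--Smith \cite{HS1998} and Thomason \cite{Th1997} decide
\emph{whether} $X$ can be built from $Y$, by comparing the zeros of
$\sP\mapsto\rho_\sP(X)$ and $\sP\mapsto\rho_\sP(Y)$. It turns out that
the remaining values say \emph{how many} copies of $Y$ are needed.

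\begin{defn}[\cite{DHKK2014}]
  The \emph{complexity} $\delta(Y,X)$ is the least $m\ge 0$ such that
  there are exact triangles $X_{i-1}\to X_i\to\Si^{n_i}Y\to$ for
  $1\le i\le m$, with $X_0=0$ and $X$ a direct summand of $X_m$. It is
  $\infty$ if there is no such $m$.
\end{defn}

Each category in Theorem~\ref{th:main} has a generator; for schemes
see \cite{BV2003}.

\begin{thm}\label{th:thick}
  Let $\C$ be as in Theorem~\ref{th:main}, with generator $G$. If
  $X\neq 0$ belongs to the thick tensor ideal generated by $Y$, then
  \[\lim_{n\to\infty}\delta(Y^{\otimes n}\otimes G,X^{\otimes n})^{1/n}
  =\max\Big(1,\ \sup_{Y\notin\sP}\frac{\rho_\sP(X)}{\rho_\sP(Y)}\Big).\]
\end{thm}

For finite $p$-local spectra we may take $G=\one$. So $X^{\wedge n}$
is a retract of a spectrum built from subexponentially many shifts of
$Y^{\wedge n}$ if and only if $k_h(X)\le k_h(Y)$ for all $h$.
Asymptotically, the attaching maps of $X$ and $Y$ create no other
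obstruction.

The same functions govern all length functions, multiplicative or not.

\begin{thm}\label{th:growth}
  Let $\C$ be as in Theorem~\ref{th:main}, with generator $G$. Let
  $\chi\neq 0$ be any length function on $\C$ and set
  $\I=\{Z\mid\chi(Z\otimes G)=0\}$. Then for each object $X$
  \[\lim_{n\to\infty}\chi(X^{\otimes n}\otimes G)^{1/n}
  =\sup_{\sP\supseteq\I}\rho_\sP(X).\]
\end{thm}

For instance, let $E_*\neq 0$ be any homology theory that sends finite
$p$-local spectra to graded modules of finite length over a graded
ring. Then there is a height $h$ such that
$(\length E_*(X^{\wedge n}))^{1/n}$ tends to $k_h(X)$ for every $X$.

Let us indicate the earlier work on which this builds. Coulembier,
Ostrik, and Tubbenhauer \cite{COT2024} recovered the dimension of a
representation by counting summands of its tensor powers, and
Coulembier, Etingof, and Ostrik \cite{CEO2023} measured objects of
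abelian tensor categories through the action of the symmetric groups.
The proof of Theorem~\ref{th:exist} adapts these ideas. Its part (2)
extends to arbitrary $\C$ the theorem of Kuhn and Lloyd \cite{KL2020}
that chromatic Smith theorems imply chromatic Floyd inequalities; like
them, we use the partitions from J.~Smith's construction
\cite[Appendix~C]{Ra1992}. Theorem~\ref{th:thick} is modelled on
Strassen's duality for asymptotic spectra \cite{St1988}, and
Theorem~\ref{th:main} may be read as the computation of such a
spectrum. For spaces of rank functions without multiplicativity, see
\cite{BWZ2025}. Other recent approaches to points of tensor
triangulated categories are in \cite{BHR2026,Sch2026}.

The thick subcategory theorem of \cite{HS1998} is used in our proofs;
we do not reprove it. We also do not know whether
Theorem~\ref{th:main} holds over every $E_\infty$-ring; see
Conjecture~\ref{co:general}.

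\section{The function attached to a point}\label{se:exist}

This section contains the proof of Theorem~\ref{th:exist}. We write
$NX$ for the direct sum of $N$ copies of $X$.

\subsection*{The local category}

The category $\C_\sP$ is again tensor triangulated in our sense
\cite[Theorem~I.3.6]{NS2018}. For each $X$ in $\C_\sP$, the object
$X\oplus\Si X$ is isomorphic to one in $\C/\sP$. Hence a tensor
product of non-zero objects in $\C_\sP$ is non-zero. It follows that
\begin{equation}\label{eq:super}
  b_\sP(X\oplus Y)\ge b_\sP(X)+b_\sP(Y),\qquad
  b_\sP(X\otimes Y)\ge b_\sP(X)b_\sP(Y).
\end{equation}
By Fekete's lemma, the limit $\rho_\sP(X)$ exists and equals
$\sup_n b_\sP(X^{\otimes n})^{1/n}$.

The cones of $p\colon\one\to\one$ and $\ell\colon\one\to\one$ have
zero tensor product for distinct prime numbers $p$ and $\ell$. So at
most one prime number is not invertible in $\C_\sP$, and we fix $p$
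such that $\C_\sP$ is $\bbZ_{(p)}$-linear.

\begin{lem}\label{le:filt}
  Consider an $R$-linear tensor triangulated category, where
  $R\subseteq\bbQ$ is a subring. Let $X$ have a finite filtration
  whose factors have direct sum $X'$, and let $e\in R\frS_n$ be an
  idempotent. Then $eX^{\otimes n}$ has a finite filtration whose
  factors have direct sum $e(X')^{\otimes n}$. If $X$ has two factors
  $A$ and $C$, then $X^{\otimes n}$ has the $n+1$ factors
  $\binom ni(A^{\otimes i}\otimes C^{\otimes n-i})$.
\end{lem}
\begin{proof}
  The finitely filtered objects form an idempotent complete stable
  $\infty$-category, which is symmetric monoidal for the Day
  convolution. Taking the underlying object and taking the associated
  graded object are exact and symmetric monoidal \cite{GP2018}. Apply
  both functors to the image of $e$ on the $n$th tensor power of the
  filtered object $X$.
\end{proof}

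\subsection*{Constituents}

Let $H$ be a finite product of symmetric groups. Both $\bbQ$ and
$\bbF_p$ are splitting fields for $H$, and therefore
\[\bbZ_{(p)}H\cong\bigoplus_D(\dim D)\,Q_D,\]
where $D$ runs through the simple $\bbF_pH$-modules and $Q_D$ is a
projective cover of $D$ over $\bbZ_{(p)}H$; see
\cite[(30.18)]{CR1981}. An object $Z$ of $\C_\sP$ with an action of
$H$ defines a contravariant additive functor $\Hom_H(-,Z)$ from
finitely generated projective $\bbZ_{(p)}H$-modules to $\C_\sP$, which
sends $\bbZ_{(p)}He$ to $eZ$. Set $Z_D=\Hom_H(Q_D,Z)$, so that
\begin{equation}\label{eq:dec}
  Z\cong\bigoplus_D(\dim D)\,Z_D.
\end{equation}
We call $D$ a \emph{constituent} of $Z$ if $Z_D\neq 0$.

\begin{lem}\label{le:const}
  \begin{enumerate}
  \item If $H'$ acts on $Z'$, then the constituents of $Z\otimes Z'$
    for $H\times H'$ are the outer tensor products of the constituents
    of $Z$ and $Z'$.
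  \item Let $F$ be restriction or induction between two such groups,
    or tensoring with a $\bbZ_{(p)}H$-lattice. The constituents of
    $FZ$ are the composition factors of the modules $FD$, where $D$ is
    a constituent of $Z$.
  \end{enumerate}
\end{lem}
\begin{proof}
  For (1), use $(Z\otimes Z')_{D\otimes D'}\cong Z_D\otimes Z'_{D'}$.
  For (2), observe that $\Hom_H(Q,Z)\neq 0$ if and only if
  $\Hom_H(Q,D)\neq 0$ for some constituent $D$. On modules, $F$ has a
  left adjoint $F'$ preserving finitely generated projectives, and
  $\Hom(Q,FZ)\cong\Hom(F'Q,Z)$. So this object is non-zero if and
  only if $\Hom(Q,FD)\neq 0$ for some constituent $D$ of $Z$.
\end{proof}

For $X\neq 0$ in $\C_\sP$ define
\[a(X)=\sup\{(\dim D)^{1/n}\mid n\ge 1,\ D\text{ a constituent of }
X^{\otimes n}\text{ for }\frS_n\},\]
and set $a(0)=0$.

\begin{lem}\label{le:upper}
  We have $a(\one)=1$, $a(\Si X)=a(X)$,
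  \[a(X)\le a(X\oplus Y)\le a(X)+a(Y),\qquad a(X\otimes Y)\le a(X)a(Y),\]
  and $a(Y)\le a(X\oplus Z)$ for each exact triangle $X\to Y\to Z\to$.
\end{lem}
\begin{proof}
  The object $(X\oplus Y)^{\otimes n}$ is the direct sum of the
  objects induced from $X^{\otimes i}\otimes Y^{\otimes n-i}$. By
  Lemma~\ref{le:const}, each of its constituents has dimension at most
  $\binom ni a(X)^ia(Y)^{n-i}\le(a(X)+a(Y))^n$ for some $i$, and those
  of $X^{\otimes n}$ are among them. For the tensor product, restrict
  $X^{\otimes n}\otimes Y^{\otimes n}$ to the diagonal of
  $\frS_n\times\frS_n$. The group $\frS_n$ acts on
  $(\Si^i\one)^{\otimes n}$ by a power of the sign. So
  $a(\Si^i\one)=1$, and hence $a(\Si X)=a(X)$. Finally, each
  constituent of $Y^{\otimes n}$ is one of $(X\oplus Z)^{\otimes n}$
  by Lemma~\ref{le:filt}.
\end{proof}

\begin{lem}\label{le:lower}
  There is a constant $c>0$, depending only on $p$, such that
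  $a(X)\ge c\,b_\sP(X)$ for all $X$.
\end{lem}
\begin{proof}
  For $r\ge 1$ consider the partition
  $((p-1)r,(p-1)(r-1),\ldots,p-1)$. Its size $n$ satisfies
  $r^2/2\le n\le pr^2$. The hook lengths in the first column are
  $p-1,2p-1,\ldots,rp-1$. Thus it is a $p$-core, and the corresponding
  Specht module $S$ over $\bbF_p$ is simple and projective. The hook
  formula gives
  \[\dim S\ge\frac{n!}{(pr)^n}\ge\Big(\frac{n}{3pr}\Big)^n
  \ge\Big(\frac{r}{6p}\Big)^n.\]

  We first show that $a(NY)\ge c_0N$ for $Y\neq 0$, where
  $c_0=1/(24p^2)$. This is clear for $N<p$. Otherwise take
  $r=\lfloor N/p\rfloor\ge N/(2p)$, so that $n\le N^2$. Up to shifts
  of direct summands, $(NY\oplus N\Si Y)^{\otimes n}$ equals
  $V\otimes Y^{\otimes n}$, where $V$ is the $n$th tensor power of a
  free $\bbZ_{(p)}$-supermodule of rank $(N|N)$. By the hook theorem
  \cite{BR1987}, $V\otimes\bbQ$ contains the irreducible
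  representation attached to each partition $\lambda$ of $n$ with
  $\lambda_{N+1}\le N$. As $n\le N^2$, these are all partitions. So
  every simple $\bbF_p\frS_n$-module is a composition factor of
  $V/pV$. Choose a constituent $D$ of $Y^{\otimes n}$. Then
  $S\otimes D^*$ is a non-zero projective module, and therefore
  \[\Hom_{\frS_n}(S,V\otimes D)\cong
  \Hom_{\frS_n}(S\otimes D^*,V/pV)\neq 0.\]
  Thus $S$ is a constituent of $V\otimes Y^{\otimes n}$ by
  Lemma~\ref{le:const}. We obtain
  $2a(NY)\ge a(NY\oplus N\Si Y)\ge r/(6p)\ge 2c_0N$.

  Now let $X=Y_1\oplus\cdots\oplus Y_N$ with all $Y_i\neq 0$. Then
  $N!\,(Y_1\otimes\cdots\otimes Y_N)$ is a direct summand of
  $X^{\otimes N}$. Hence
  $a(X)^N\ge a(X^{\otimes N})\ge c_0N!\ge(c_0N/3)^N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:exist}]
  We have $a\le\rho_\sP$ by \eqref{eq:dec}. On the other hand,
  $c\,b_\sP(X^{\otimes n})\le a(X^{\otimes n})\le a(X)^n$ for all $n$.
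  Thus $\rho_\sP=a$.

  (1) The zeros of $\rho_\sP$ are evidently the objects of $\sP$. In
  view of Lemma~\ref{le:upper}, it remains to show that
  $\rho_\sP(X\otimes Y)\ge\rho_\sP(X)\rho_\sP(Y)$ and
  $\rho_\sP(X\oplus Y)\ge\rho_\sP(X)+\rho_\sP(Y)$ for $X,Y\notin\sP$.
  The first inequality is immediate from \eqref{eq:super}. For the
  second, let $0<s<\rho_\sP(X)$ and $0<t<\rho_\sP(Y)$. There is
  $\varepsilon>0$ with $b_\sP(X^{\otimes i})\ge\varepsilon s^i$ and
  $b_\sP(Y^{\otimes i})\ge\varepsilon t^i$ for all $i\ge 0$. Then
  \eqref{eq:super} and the binomial formula give
  $b_\sP((X\oplus Y)^{\otimes n})\ge\varepsilon^2(s+t)^n$.

  (2) If $\sP\subseteq\sQ$, there is a tensor functor
  $\C_\sP\to\C_\sQ$, and the same $p$ serves for both categories. Each
  constituent of $X^{\otimes n}$ in $\C_\sQ$ is one in $\C_\sP$, so
  $\rho_\sQ\le\rho_\sP$. For the converse, compare the zeros.

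  (3) The induced tensor functor $\C_\sP\to\D_\sQ$ annihilates no
  non-zero object. So $X^{\otimes n}$ and $(FX)^{\otimes n}$ have the
  same constituents.
\end{proof}

For perfect complexes over a field, $b_0(X)$ is the total dimension of
the cohomology of $X$, and so is $\rho_0(X)$. Thus part (3) computes
$\rho_\sP$ whenever $\sP$ is the kernel of a tensor functor to such a
category.

\section{Proof of the main theorem}\label{se:main}

A length function $\chi$ takes the same value on the source and the
target of a morphism whose cone lies in the thick subcategory
$\Ker\chi=\{X\mid\chi(X)=0\}$. So $\chi$ descends to the quotient by
any thick subcategory of $\Ker\chi$. It extends to an idempotent
completion by $\chi(X)=\frac12\chi(X\oplus\Si X)$. Both operations
preserve multiplicativity, the first one for quotients by ideals.

Let $\rho$ be a multiplicative length function. Then $\sP=\Ker\rho$ is
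prime, and we view $\rho$ also as a function on $\C_\sP$. To prove
Theorem~\ref{th:main} we must show that $\rho=\rho_\sP$, and that
$\rho_\sQ$ is finite for every prime $\sQ$. In the cases (1) and (4)
finiteness is clear, since $\one$ is a generator.

\subsection*{A lower bound}

\begin{lem}\label{le:dual}
  We have $\rho(X)\rho(X^\vee)\ge\rho_\sP(X)^2$ for all $X$. In
  particular, $\rho\le\rho_\sP$ implies $\rho=\rho_\sP$.
\end{lem}
\begin{proof}
  An object $Y\neq 0$ of $\C_\sP$ is a direct summand of
  $Y\otimes Y^\vee\otimes Y$. As $\rho(Y)>0$, this gives
  $\rho(Y)\rho(Y^\vee)\ge 1$. If $X^{\otimes n}$ is a direct sum of
  non-zero objects $Y_1,\ldots,Y_N$, then the Cauchy--Schwarz
  inequality yields
  \[\rho(X)^n\rho(X^\vee)^n=\sum_i\rho(Y_i)\sum_i\rho(Y_i^\vee)\ge N^2.\]
  This proves the first assertion. The second follows since
  $\rho_\sP(X^\vee)=\rho_\sP(X)$.
\end{proof}

\subsection*{Schemes}

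Let $\C$ be the category of perfect complexes on a quasi-compact and
quasi-separated scheme. Each prime is of the form
$\sP=\{X\mid X\otimes k(x)=0\}$ for a point $x$ of the scheme
\cite{Th1997,BKS2007}, and $\C_\sP$ identifies with
$\per\mathcal O_x$ by the localisation theorem of \cite{TT1990}.
Theorem~\ref{th:exist}(3) gives
\[\rho_\sP(X)=\dim_{k(x)}H^*(X\otimes k(x)).\]
This number is finite, and it is the total rank of a minimal free
complex representing $X$ over $\mathcal O_x$. Thus
$\rho(X)\le\rho_\sP(X)$ by subadditivity, and Lemma~\ref{le:dual}
proves case (3).

\subsection*{Rational ring spectra}

Let $\C$ be as in case (4). An object $X$ is a direct summand of an
object with a finite filtration whose factors are, say, $m$ shifts of
$\one$. Let $V$ be the corresponding graded $\bbQ$-vector space of
dimension $m$. For each partition $\lambda$ of $n$ choose a primitive
idempotent $e_\lambda\in\bbQ\frS_n$, and let $f_\lambda$ be the degree
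of the corresponding representation. Then
\[\dim e_\lambda V^{\otimes n}\le\dim\End_{\frS_n}(V^{\otimes n})
\le(n+1)^{m^2},\]
because $\frS_n$ permutes a basis of $\End(V)^{\otimes n}$ up to signs,
with at most $(n+1)^{m^2}$ orbits. Lemma~\ref{le:filt} gives
$\rho(e_\lambda X^{\otimes n})\le(n+1)^{m^2}$. Since
$X^{\otimes n}\cong\bigoplus_\lambda f_\lambda\,e_\lambda X^{\otimes n}$,
we obtain
\[\rho(X)^n\le(n+1)^{m^2}\sum_{e_\lambda X^{\otimes n}\notin\sP}f_\lambda
\le(n+1)^{m^2}b_\sP(X^{\otimes n}).\]
Thus $\rho\le\rho_\sP$, and Lemma~\ref{le:dual} proves case (4).

\subsection*{Finite spectra}

Now let $\rho$ be a multiplicative length function on finite $p$-local
spectra. Counting cells only gives $\rho\le k_\infty$. To go further,
we extend $\rho$ to the Brown--Peterson spectrum $BP$ by averaging
over skeleta. This imitates the construction of ranks over amenable
algebras from F{\o}lner sequences \cite{El2003}.

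Write $H_*$ for mod $p$ homology and $\beta_i(M)=\dim H_i(M)$. A
$p$-local spectrum $M$ has \emph{finite type} if it is bounded below
and its integral homology groups are finitely generated over
$\bbZ_{(p)}$. Then $M$ has a minimal cell structure, with $\beta_i(M)$
cells in dimension $i$, and we denote its skeleta by $M^{(N)}$. In
particular,
\begin{equation}\label{eq:cells}
  \rho(X)\le k_\infty(X)\qquad\text{for all finite }X.
\end{equation}

\begin{lem}\label{le:even}
  If a finite spectrum $W$ has only even cells, then
  $\rho(W)=k_\infty(W)$.
\end{lem}
\begin{proof}
  By the thick subcategory theorem \cite[Theorem~7]{HS1998}, every
  proper thick subcategory consists of rationally acyclic spectra.
  Parts (2) and (3) of Theorem~\ref{th:exist} thus give
  $\rho_\sP\ge k_0$. By Lemma~\ref{le:dual},
  \[\rho(W)\rho(W^\vee)\ge k_0(W)^2=k_\infty(W)k_\infty(W^\vee).\]
  Now apply \eqref{eq:cells} to $W$ and $W^\vee$.
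\end{proof}

Set $c(N)=\sum_{i\le N}\beta_i(BP)$. The ring $H_*(BP)$ is polynomial
on generators of degrees $2(p^i-1)$, $i\ge 1$. So
$c(N)\le(N+1)^{\log_2(N+2)}$ grows subexponentially. Hence for each
$j\ge 1$ there is $N_j\ge j$ with
\begin{equation}\label{eq:folner}
  c(N_j+j)\le(1+1/j)\,c(N_j-j).
\end{equation}
Set $c_j=c(N_j)$. Let $\Sc$ be the full subcategory of the stable
homotopy category formed by the $p$-local spectra $M$ of finite type
such that, as $j\to\infty$,
\[\sum_{i\le N_j}\beta_i(M)=O(c_j)\qquad\text{and}\qquad
\beta_{N_j+k}(M)=o(c_j)\quad\text{for each }k\in\bbZ.\]
This is a triangulated subcategory, so it is closed under smashing
with finite spectra. It contains $BP$ by \eqref{eq:folner}.

\begin{prop}\label{pr:extend}
  There is a length function $\tilde\rho$ on $\Sc$ such that
  $\tilde\rho(BP)=1$ and
  \[\tilde\rho(M\wedge X)=\tilde\rho(M)\rho(X)\]
  for all $M$ in $\Sc$ and all finite $X$.
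\end{prop}
\begin{proof}
  An \emph{approximation} of $M\in\Sc$ is a sequence of maps
  $W_j\to M$ from finite spectra such that, for some $k\ge 0$ not
  depending on $j$,
  \[H_i(W_j)\xrightarrow{\ \sim\ }H_i(M)\ \text{ for }i<N_j-k
  \qquad\text{and}\qquad\sum_{i\ge N_j-k}\beta_i(W_j)=o(c_j).\]
  We may always increase $k$. The skeleta $M^{(N_j)}$ form an
  approximation.

  Given an approximation, set $L=N_j-k-1$. The cone of $W_j\to M$ is
  $L$-connected, so $M^{(L)}\to M$ lifts to $W_j$. The lift is an
  isomorphism on $H_i$ for $i\le L$, and so its cone has $o(c_j)$
  cells. By \eqref{eq:cells} we have
  $|\rho(W_j)-\rho(M^{(L)})|=o(c_j)$. Thus the sequence
  $\rho(W_j)/c_j$ is bounded, and its limit along a fixed
  non-principal ultrafilter does not depend on the approximation. We
  define $\tilde\rho(M)$ to be this limit.

  Direct sums and shifts of approximations are approximations, so
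  $\tilde\rho$ is additive and invariant under $\Si$. Let
  $M'\to M\to M''\to$ be an exact triangle in $\Sc$. Cellular
  approximation gives a morphism to it from an exact triangle
  \[M'^{(N_j)}\lto M^{(N_j)}\lto W_j\lto.\]
  By the five lemma, $H_i(W_j)\to H_i(M'')$ is bijective for
  $i\le N_j$, and the homology of $W_j$ in higher degrees has
  dimension at most $\beta_{N_j}(M')$. So $(W_j)$ approximates $M''$,
  and $\tilde\rho(M)\le\tilde\rho(M')+\tilde\rho(M'')$ follows.

  By the K\"unneth formula, $M^{(N_j)}\wedge X$ approximates
  $M\wedge X$. This gives the product formula. Finally,
  $\rho(BP^{(N_j)})=c_j$ by Lemma~\ref{le:even}.
\end{proof}

Work in the homotopy category of modules over the $p$-localisation of
$MU$, which we again call $MU$. Set $v_0=p$, lift the usual generators
$v_1,v_2,\ldots$ of $BP_*$ to $MU_*$, and let
\[BP/I_h=BP\wedge_{MU}MU/v_0\wedge_{MU}\cdots\wedge_{MU}MU/v_{h-1}.\]
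This is the spectrum usually denoted $P(h)$. We have $BP/I_0=BP$, and
$BP/I_{h+1}$ is the cone of $v_h$ on $BP/I_h$. So all these spectra
belong to $\Sc$. We need two facts about $E=BP/I_h$, which hold for
every $p$.
\begin{enumerate}
\item[(a)] $E$ is an associative and unital ring object in the
  homotopy category of $MU$-modules \cite[\S2 and
  Proposition~3.1]{Str1999}.
\item[(b)] For finite $X$, the module $v_h^{-1}E_*(X)$ is free of rank
  $k_h(X)$ over $v_h^{-1}E_*$. This is clear for $h=0$ and a theorem
  of Johnson and Wilson \cite[Theorem~3.1]{JW1975} for $h\ge 1$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{th:morava}]
  Each $k_h$ is a multiplicative length function, by the K\"unneth
  formula for $K(h)$. For the converse we distinguish two cases.

  Suppose first that $\tilde\rho(BP/I_h)>0$ for all $h$. Fix a finite
  $X\neq 0$, and choose $h\ge 1$ such that $2p^h-2$ exceeds the
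  difference between the dimensions of any two cells of $X$. For
  $E=BP/I_h$ we have $E_*=\bbF_p[v_h,v_{h+1},\ldots]$, so the
  Atiyah--Hirzebruch spectral sequence for $E_*(X)$ collapses. Thus
  $E_*(X)$ is free of rank $k_\infty(X)$, and by (a) the spectrum
  $E\wedge X$ is a sum of $k_\infty(X)$ shifts of $E$. Hence
  $\tilde\rho(E)\rho(X)=\tilde\rho(E)k_\infty(X)$, and
  $\rho=k_\infty$.

  Otherwise there is $h\ge 0$ with
  $\tilde\rho(BP/I_h)>0=\tilde\rho(BP/I_{h+1})$. Set $E=BP/I_h$ and
  $v=v_h$. Let $\E$ be the graded category whose objects are the
  finite spectra, with $\Hom_\E(A,B)=[A,E\wedge B]_*$ and composition
  given by the product of $E$. It is $MU_*$-linear by (a), and so is
  the functor $A\mapsto E\wedge A$ from $\E$ to $MU$-modules.

  Fix a finite $X$. By (b) there are a sum $V$ of $k_h(X)$ spheres and
  a morphism $\xi\colon V\to X$ in $\E$ such that
  $v^{-1}\Hom_\E(A,\xi)$ is bijective when $A$ is a sphere. By
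  induction on the number of cells, this holds for all $A$. So $\xi$
  is invertible in $v^{-1}\E$ by Yoneda's lemma. Thus there is $\eta$
  in $\E$ such that $\xi\eta$ and $\eta\xi$ are multiplication by a
  power of $v$. For finite $A$, the cone of $v$ on $E\wedge A$ is
  $BP/I_{h+1}\wedge A$, which lies in $\Ker\tilde\rho$. It follows
  that $\xi$ induces an isomorphism $E\wedge V\cong E\wedge X$ in
  $\Sc/\Ker\tilde\rho$. Hence
  $\tilde\rho(E)k_h(X)=\tilde\rho(E)\rho(X)$, and $\rho=k_h$.
\end{proof}

The functions $k_h$ have pairwise different kernels \cite{Mi1985}.
Both $\rho$ and $\rho_\sP$ are among them, and so $\rho=\rho_\sP$.
This is case (1) of Theorem~\ref{th:main} for $p$-local spectra. A
multiplicative length function on all finite spectra vanishes on the
mod $\ell$ Moore spectrum for every prime number $\ell$ other than a
suitable $p$. So it factors through $p$-localisation, and
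Theorem~\ref{th:exist}(3) completes case (1).

\subsection*{Equivariant spectra}

Write $\SH(\Ga)^c$ for the compact genuine $\Ga$-spectra and $\SH^c$
for the finite spectra. For a subgroup $H$, the geometric fixed points
$\Phi^H\colon\SH(H)^c\to\SH^c$ and the inflation
$\Inf_H\colon\SH^c\to\SH(H)^c$ are tensor functors with
$\Phi^H\Inf_H\cong\mathrm{id}$. Moreover, $\Phi^H$ identifies $\SH^c$
with the quotient of $\SH(H)^c$ by the thick subcategory generated by
the orbits $H/K_+$ with $K\neq H$. Every prime of $\SH(\Ga)^c$ is the
preimage of a prime of $\SH^c$ under some $\Phi^H\Res_H$. For these
facts see \cite[\S\S2, 4]{BS2017}. The last one shows that all
$\rho_\sQ$ are finite.

Given a multiplicative length function $\rho$ on $\SH(\Ga)^c$, choose
$H$ minimal with $\rho(\Ga/H_+)\neq 0$. Then
\[\chi(Z)=\rho(\Ga_+\wedge_HZ)/\rho(\Ga/H_+)\]
is a length function on $\SH(H)^c$. It vanishes on $H/K_+$ for
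$K\neq H$, so $\chi(Z)=\chi(\Inf_H\Phi^HZ)$. The projection formula
gives $\chi\circ\Res_H=\rho$. As $\Inf_H=\Res_H\Inf_\Ga$, we find
\[\rho=(\rho\circ\Inf_\Ga)\circ\Phi^H\Res_H.\]
By case (1), $\rho\circ\Inf_\Ga$ is the function attached to a prime
of $\SH^c$. Thus $\rho=\rho_\sP$ by Theorem~\ref{th:exist}(3). This
proves case (2) and completes the proof of Theorem~\ref{th:main}.\qed

\section{Growth of tensor powers}\label{se:growth}

In this section $\C$ is any tensor triangulated category with a
generator $G$. We abbreviate $X\otimes Y$ to $XY$ and $X^{\otimes n}$
to $X^n$. The following inequalities are immediate from the
definitions and the octahedral axiom; here $\chi$ is a length function
and the complexities on the right are assumed to be finite.
\begin{gather*}
  \delta(Z,X)\le\delta(Z,Y)\delta(Y,X),\qquad
  \delta(YY',XX')\le\delta(Y,X)\delta(Y',X'),\\
  \chi(X)\le\delta(Y,X)\chi(Y).
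\end{gather*}
The thick tensor ideal $\langle Y\rangle$ has the generator $YG$.
Since $Y$ is a direct summand of $YY^\vee Y$, each $Y^nG$ with
$n\ge 1$ is a generator of $\langle Y\rangle$ as well.

\subsection*{Eigenvalues}

Let $\M$ be a thick tensor ideal with generator $U$. The length
functions on $\M$ form a convex cone, which we endow with the topology
of pointwise convergence. A function $\chi\neq 0$ has $\chi(U)>0$, and
those with $\chi(U)=1$ form a compact set because
$\chi(Z)\le\delta(U,Z)$. Call a closed convex subcone $K$
\emph{stable} if $\chi(A\otimes-)\in K$ for all $\chi\in K$ and
$A\in\C$. A function $\rho$ on $\Ob\C$ is an \emph{eigenvalue} of $K$
if there is $0\neq\chi\in K$ with
\[\chi(AZ)=\rho(A)\chi(Z)\qquad\text{for all }A\in\C,\ Z\in\M.\]
Then $\rho(A)=\chi(AU)/\chi(U)$ is a multiplicative length function on
$\C$. If $\M=\langle Y\rangle$, then $\rho(Y)>0$, since $YU$ is also a
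generator of $\M$.

The next lemma is a fixed point argument of Krein--Rutman type.

\begin{lem}\label{le:eigen}
  Every stable cone $K\neq 0$ has an eigenvalue.
\end{lem}
\begin{proof}
  By compactness and Zorn's lemma we may assume that $K$ is a minimal
  non-zero stable cone. Fix $A\in\C$. The map
  \[\chi\longmapsto\frac{\chi+\chi(A\otimes-)}{1+\chi(AU)}\]
  is a continuous self-map of the compact convex set
  $\{\chi\in K\mid\chi(U)=1\}$. It has a fixed point by the
  Schauder--Tychonoff theorem. So for some $\lambda$ the cone
  $\{\chi\in K\mid\chi(A\otimes-)=\lambda\chi\}$ is non-zero. It is
  stable since $\otimes$ is symmetric, and therefore equals $K$.
\end{proof}

\begin{prop}\label{pr:compare}
  Let $K$ be a stable cone, $X,Y\in\C$, and $s>0$. Suppose that
  $\rho(X)<s\rho(Y)$ for each eigenvalue $\rho$ of $K$. Then there is
  a constant $c>0$ such that
  \[\chi(X^nU)\le cs^n\chi(Y^nU)\qquad\text{for all }\chi\in K,\ n\ge 1.\]
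\end{prop}
\begin{proof}
  Otherwise there are, for each $j\ge 1$, some $\chi\in K$ and
  $n\ge 1$ with $\chi(X^nU)>js^n\chi(Y^nU)$. Define $\psi_j\in K$ by
  \[\psi_j(Z)=\sum_{i=0}^{n-1}s^{n-1-i}\chi(X^iY^{n-1-i}Z).\]
  With $d=\delta(U,XU)$ we have
  $0<\chi(X^nU)\le\psi_j(XU)\le d\,\psi_j(U)$. After rescaling $\chi$
  we may assume $\psi_j(U)=1$, and then $s^n\chi(Y^nU)<d/j$. For
  $Z\in\M$, a telescoping sum gives
  \[\psi_j(XZ)-s\psi_j(YZ)=\chi(X^nZ)-s^n\chi(Y^nZ)
  \ge-\delta(U,Z)\,d/j.\]
  So a cluster point of $(\psi_j)$ is a non-zero element of the stable
  cone
  \[\{\psi\in K\mid\psi(XZ)\ge s\psi(YZ)\text{ for all }Z\in\M\}.\]
  By Lemma~\ref{le:eigen} this cone has an eigenvalue $\rho$. It
  satisfies $\rho(X)\ge s\rho(Y)$, which is a contradiction.
\end{proof}

\subsection*{From inequalities to filtrations}

The complexity is not additive on direct sums, so it cannot be
computed by linear duality directly. We pass through a preorder
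instead. Let $\preceq$ be the preorder on the isomorphism classes of
objects of $\M$ that is generated by the \emph{elementary relations}
\begin{itemize}
\item[--] $A\preceq A\oplus C$, and
\item[--] $B\preceq A\oplus\Si^iC$ for each exact triangle
  $A\to B\to C\to$ and each $i\in\bbZ$.
\end{itemize}
It is preserved by adding an object of $\M$ and by tensoring with an
object of $\C$. The additive and monotone maps to $\bbR_{\ge 0}$ are
precisely the length functions on $\M$. If $B$ generates $\M$, then
$Z\preceq\delta(B,Z)\,B$ for all $Z\in\M$.

\begin{lem}\label{le:poly}
  If $A\preceq B$, then there is $\ell\ge 0$ such that
  $\delta(B^j,A^j)\le(j+1)^\ell$ for all $j\ge 1$.
\end{lem}
\begin{proof}
  It suffices to prove this with $\ell=1$ for the elementary
  relations. For a direct summand it is clear. Given an exact triangle
  $A\to B\to C\to$, the object $B^j$ has a filtration with $j+1$
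  factors by Lemma~\ref{le:filt}, and each factor is a shift of a
  direct summand of $(A\oplus\Si^iC)^j$.
\end{proof}

Theorem~\ref{th:thick} follows from Theorem~\ref{th:main} and the next
result.

\begin{thm}\label{th:duality}
  Let $0\neq X\in\langle Y\rangle$. Then
  $\delta(Y^nG,X^n)^{1/n}$ converges to the supremum $\sigma$ of $1$
  and the numbers $\rho(X)/\rho(Y)$, where $\rho$ runs through the
  multiplicative length functions on $\C$ with $\rho(Y)>0$.
\end{thm}
\begin{proof}
  Set $\delta_n=\delta(Y^nG,X^n)$ and $g=\delta(G,G^2)$. Then
  $1\le\delta_n<\infty$ and $\delta_{m+n}\le g\delta_m\delta_n$. So
  $t=\lim\delta_n^{1/n}$ exists by Fekete's lemma. From
  $\rho(X)^n\le\delta_n\rho(Y)^n\rho(G)$ we get $t\ge\sigma$.

  Let $s>\sigma$. Apply Proposition~\ref{pr:compare} to
  $\M=\langle Y\rangle$, $U=YG$, and the cone of all length functions
  on $\M$, and let $c$ be the resulting constant. Fix $n\ge 1$ and an
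  integer $m$ with $cs^n<m\le cs^n+1$. Then
  $\chi(X^nU)<\chi(m\,Y^nU)$ for all $\chi\neq 0$. By
  Lemma~\ref{le:separate} there is an integer $b\ge 1$ with
  \[b\,X^nU\preceq bm\,Y^nU.\]
  Using this relation $k$ times, replacing one factor $X^n$ at each
  step, we obtain
  \[A:=X^{nk}U\preceq b\,X^{nk}U\preceq bm^k\,Y^{nk}U=:B.\]
  Set $N=nk+1$ and choose $\ell$ as in Lemma~\ref{le:poly}. For all
  $j\ge 1$ we have
  \[\delta_{Nj}\le\delta(Y^{Nj}G,B^j)\,\delta(B^j,A^j)\,\delta(A^j,X^{Nj})
  \le(gbm^k)^j(j+1)^\ell\delta(U,X)^j.\]
  Letting $j\to\infty$ gives $t^{nk+1}\le gb\,\delta(U,X)\,m^k$. As
  $b$ does not depend on $k$, letting $k\to\infty$ gives
  $t^n\le m\le cs^n+1$. This holds for all $n$, and $s>1$. Thus
  $t\le s$.
\end{proof}

\subsection*{Arbitrary length functions}

\begin{proof}[Proof of Theorem~\ref{th:growth}]
  The objects $Z$ with $\chi(ZG)=0$ form a proper thick tensor ideal
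  $\I$ on which $\chi$ vanishes. Set
  $\sigma=\sup_{\sP\supseteq\I}\rho_\sP(X)$.

  The length functions on $\C$ that vanish on $\I$ form a stable cone.
  By Theorem~\ref{th:main}, its eigenvalues are of the form $\rho_\sP$
  with $\sP\supseteq\I$. For $s>\sigma$, Proposition~\ref{pr:compare}
  with $Y=\one$ gives $\chi(X^nG)\le cs^n\chi(G)$. So the upper limit
  is at most $\sigma$.

  Now let $\sP\supseteq\I$ and $0<s<\rho_\sP(X)$. The multiplicative
  length functions $\rho$ with $\rho(X)\le s$ form a compact set
  $\Delta$, since $\rho(Z)\le\delta(G,ZG)$ for all $Z$. Each of them
  is of the form $\rho_\sQ$, and $\sQ\not\subseteq\sP$ by
  Theorem~\ref{th:exist}(2). So it vanishes on some object
  $Z\notin\sP$. The condition $\rho(Z)=0$ is open, because it is
  equivalent to $\rho(Z)<1$. Taking a finite tensor product, we find
  $Y\notin\sP$ such that $\rho(Y)=0$ for all $\rho\in\Delta$.

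  Thus each eigenvalue $\rho$ of the cone of all length functions on
  $\langle Y\rangle$ satisfies $\rho(\one)<s^{-1}\rho(X)$. Since
  $Y\notin\I$, Proposition~\ref{pr:compare} gives
  \[0<\chi(YG)\le cs^{-n}\chi(X^nYG)\le cs^{-n}\delta(G,YG)\,\chi(X^nG).\]
  So the lower limit is at least $s$, and hence at least $\sigma$.
\end{proof}

\section{Examples}

\begin{exm}
  The rate in Theorem~\ref{th:thick} may be attained only at an
  intermediate height. Let $p$ be odd, $S$ the $p$-local sphere, and
  $V(1)$ the cone of the Adams self-map of the Moore spectrum $S/p$.
  For $X=S\vee S/p$ and $Y=S\vee V(1)$, the sequences
  $(k_0,k_1,k_2,\ldots)$ are $(1,3,3,\ldots)$ and $(1,1,5,5,\ldots)$.
  Hence
  \[\delta(Y^{\wedge n},X^{\wedge n})=3^{n+o(n)}\qquad\text{and}\qquad
  \delta(X^{\wedge n},Y^{\wedge n})=(5/3)^{n+o(n)}.\]
\end{exm}

\begin{exm}
  Let $F$ be a finite spectrum of type $h\ge 1$ with a $v_h$-self-map
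  of degree $d>0$. For finite $X$, the groups
  $\pi_iL_{K(h)}(F\wedge X)$ are finite \cite[\S8]{HSt1999} and
  periodic with period $d$. The sum of their lengths over one period
  is a length function with the same kernel as $k_h$. So
  Theorem~\ref{th:growth} gives
  \[\lim_{n\to\infty}\Big(\sum_{i=1}^{d}\log_p
  \big|\pi_iL_{K(h)}(F\wedge X^{\wedge n})\big|\Big)^{1/n}=k_h(X).\]
\end{exm}

\begin{exm}
  Irrational values do occur in Theorem~\ref{th:exist}. Consider the
  stable module category of a cyclic group of odd prime order $p$ over
  $\bbF_p$, with $\sP=0$. The indecomposable modules $M_i$ of
  dimension $1\le i<p$ satisfy
  $M_2\otimes M_i\cong M_{i-1}\oplus M_{i+1}$, where $M_0=M_p=0$. So
  $b_\sP(M_2^{\otimes n})$ counts walks in a diagram of type
  $A_{p-1}$, and $\rho_\sP(M_2)=2\cos(\pi/p)$.
\end{exm}

\begin{exm}
  Theorem~\ref{th:main} needs some finiteness assumption. The bounded
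  derived category of finite dimensional representations of
  $\mathbb G_m$ over a field has a single prime. For each $q>0$ there
  is a multiplicative length function with value $q^i$ on the
  character of weight $i$.
\end{exm}

The last category has no generator. We expect that this is the only
obstruction.

\begin{conj}\label{co:general}
  If $\C$ has a generator and all $\rho_\sP$ are finite, then every
  multiplicative length function on $\C$ is of the form $\rho_\sP$.
\end{conj}

The proofs in \S\ref{se:growth} show that Theorems~\ref{th:thick}
and~\ref{th:growth} hold for each category for which the conjecture is
true.

\appendix

\section{A separation lemma}

The following is a standard consequence of the Hahn--Banach theorem;
compare \cite{GH1976}. We include the proof.

\begin{lem}\label{le:separate}
  Let $(M,+)$ be a commutative monoid with a translation invariant
  preorder $\preceq$ such that $0\preceq Z$ for all $Z$. Let
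  $A,B\in M$, and suppose that each element of $M$ lies below a
  multiple of $B$. If $\chi(A)<\chi(B)$ for each non-zero additive and
  monotone map $\chi\colon M\to\bbR_{\ge 0}$, then $bA\preceq bB$ for
  some integer $b\ge 1$.
\end{lem}
\begin{proof}
  Let $V$ be the Grothendieck group of $M$ tensored with $\bbQ$. The
  positive rational multiples of the elements $[Z']-[Z]$ with
  $Z\preceq Z'$ form a convex cone $V^+$. Set
  \[q(v)=\inf\{\lambda\in\bbQ\mid\lambda[B]-v\in V^+\}\in[-\infty,\infty).\]
  This function is subadditive and positively homogeneous. Suppose
  that $q([A])\ge 1$. Then $q$ is real valued, since
  $q([A])\le q(v)+q([A]-v)$. The Hahn--Banach theorem gives a
  $\bbQ$-linear map $\chi\colon V\to\bbR$ with $\chi\le q$ and
  $\chi([A])=q([A])$. It is non-negative on $V^+$, and
  $\chi([B])\le 1\le\chi([A])$. This contradicts the assumption.

  So $q([A])<1$. Clearing denominators and torsion, we find integers
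  $0\le a<a'$ and elements $Z\preceq Z'$ and $W$ with
  $a'A+Z'+W=aB+Z+W$. For $C=Z+W$ this gives $a'A+C\preceq aB+C$, and
  by induction $ka'A+C\preceq kaB+C$ for all $k\ge 1$. Choose $k\ge 1$
  with $C\preceq kB$. Then $ka'A\preceq k(a+1)B\preceq ka'B$.
\end{proof}

\end{document}
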